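\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}^{d-1}}
\newcommand{\leb}{\mathcal{L}^d}
\newcommand{\hau}{\mathcal{H}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\esp}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cubes}{\mathcal{D}}
\newcommand{\fam}{\mathcal{F}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\gene}[1]{\langle #1\rangle}
\DeclareMathOperator{\capa}{cap}

\renewcommand{\theenumi}{\alph{enumi}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lem}[prp]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Null unions of spheres and tree-indexed Markov chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $d\geq 3$, we characterize the sets $E\subseteq\R^d$ such that some Lebesgue null set contains a sphere centered at every point of $E$. They are exactly the sets of zero capacity for the kernel $1/|x-y|$, that is, the polar sets when $d=3$. This settles the critical case left open by the theorems of Mitsis and Oberlin. We also find the least possible volume of such a union up to a constant factor, prove the same criterion for hyperplanes with prescribed normals, and show that it fails for circles in the plane. The radii are chosen with the help of a tree-indexed Markov chain.
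\end{abstract}

\maketitle

\section{Introduction}\label{secintro}

Let us call a set $E\subseteq\R^d$ (with $d\geq 2$) {\em packable} if one can choose a sphere centered at each point of $E$ in such a way that the union of these spheres has Lebesgue measure zero. Our aim is to characterize the packable sets in every dimension $d\geq 3$. To do so, we pick the radii at random and view the spheres passing through a given point as the survivors of a branching population. We first review what is known about the problem, and then describe the construction.

\medskip

The subject goes back to A.~Besicovitch \cite{Besicovitch}, who found a planar null set containing a line in every direction. A.~Besicovitch and R.~Rado \cite{BesicovitchRado}, and independently J.~Kinney \cite{Kinney}, did the same with circles of every radius. Prescribing the centers is more restrictive. The spherical maximal theorem of E.~Stein \cite{Stein} shows that a set of positive Lebesgue measure is not packable when $d\geq 3$, and the planar case is due to J.~Bourgain \cite{Bourgain} and J.~Marstrand \cite{Marstrand87}. On the other hand, M.~Talagrand \cite{Talagrand} proved that a line in the plane is packable. General constructions for smooth families were later given by E.~Sawyer \cite{Sawyer} and L.~Wisewell \cite{Wisewell}. For hypersurfaces, they apply to families with one prescribed real parameter.

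The threshold is known at the level of Hausdorff dimension. T.~Mitsis \cite{Mitsis} showed that a Borel set of dimension larger than one is not packable when $d\geq 3$, see also D.~Oberlin \cite{OberlinSpheres}, and T.~Wolff \cite{Wolff} obtained the same conclusion in the plane. Conversely, a set of zero length is trivially packable, with all radii equal to one. We refer to T.~Keleti \cite{Keleti} for a survey. These theorems leave open the case of a general set of dimension exactly one and, to our knowledge, no necessary and sufficient condition was available in any dimension.

The situation is similar for hyperplanes. J.~Marstrand \cite{Marstrand79} and K.~Falconer \cite{Falconer80} proved that, for $d\geq 3$, a null set cannot contain a translate of every hyperplane. D.~Oberlin \cite{OberlinPlanes} showed that a set of normal directions of dimension larger than one is already an obstruction. Again, dimension one was left undecided.

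\medskip

Our approach comes from the study of random fractals by A.~Durand \cite{Durand}. There, a fractal is formed by the rays of a tree along which a tree-indexed Markov chain, whose transitions change with the generation, remains in a distinguished state. Its emptiness is read from a recursion between extinction probabilities. That recursion is controlled by its second-order term, as in the work of A.~Agresti \cite{Agresti} on branching processes in varying environment, and the size of the fractal is related to flows through the tree, following K.~Falconer \cite{Falconer86}. We apply this scheme to the set of centers whose sphere passes through a fixed point, which we want to be empty. Our chain has a continuous state space and its transitions vary from vertex to vertex.

Here is the construction. For $k\geq 0$, let $\cubes_k$ be the collection of the cubes $4^{-k}(n+[0,1)^d)$, with $n\in\Z^d$. A cube $Q\in\cubes_k$ has generation $\gene{Q}=k$ and center $c_Q$. Its sons are the $M=4^d$ cubes of $\cubes_{k+1}$ that it contains. Let $(\xi_Q)$ be independent random variables, uniform on $[-1,1]$, and put
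\[
w_k=6\sqrt{d}\,4^{-k}.
\]
Given an initial generation $j\geq 0$, define for $\gene{Q}\geq j$ and $a\in\R^d$
\begin{equation}\label{defW}
W_Q=\sum_{P\supseteq Q,\ \gene{P}\geq j} w_{\gene{P}}\,\xi_P
\qquad\text{and}\qquad
b(a)=\lim_{k\to\infty}W_{Q_k(a)},
\end{equation}
where $Q_k(a)$ is the cube of $\cubes_k$ containing $a$. For $a\in Q\in\cubes_k$ with $k\geq j$,
\begin{equation}\label{basic}
|a-c_Q|\leq\frac{w_k}{12},\qquad |b(a)-W_Q|\leq\frac{w_k}{3},\qquad \max(|W_Q|,|b(a)|)\leq\frac{4w_j}{3}.
\end{equation}
Let $j_0$ be the least integer with $w_{j_0}\leq 3/8$. Taking $j=j_0$, we attach to the point $a$ the radius
\begin{equation}\label{defr}
r(a)=\frac{3}{2}+b(a)\in[1,2].
\end{equation}
A point $z$ lies on the corresponding sphere exactly when $b(a)=\ph(a)$, where $\ph(a)=|z-a|-3/2$. All that we shall use about $\ph$ is that it is $1$-Lipschitz. By (\ref{basic}), the equality $b(a)=\ph(a)$ forces the tree-indexed Markov chain
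\begin{equation}\label{defY}
Y_Q=\frac{W_Q-\ph(c_Q)}{w_{\gene{Q}}}
\end{equation}
to stay in $[-1/2,1/2]$ along the cubes containing $a$. We prove that the probability that this happens for some $a\in E$ is bounded by a multiple of the capacity of $E$.

Several other ideas are borrowed from earlier work. The link between survival on a tree and capacity was discovered by R.~Lyons \cite{Lyons}, and the passage from trees to Euclidean space is due to R.~Pemantle and Y.~Peres \cite{PemantlePeres}. Percolation on trees was used to produce sets with small projections by Y.~Peres and B.~Solomyak \cite{PeresSolomyak}, and to produce random Kakeya sets by M.~Bateman and N.~Katz \cite{BatemanKatz}; see also \cite{Hunter} for a related random construction. Our lower bounds on volumes use the classical $L^2$ argument of A.~C\'ordoba \cite{Cordoba}, which was applied to spheres in \cite{KolasaWolff,Mitsis}, and we claim no novelty for that step. What is new is that this bound is attained, up to a constant, for every set of centers when $d\geq 3$, and that the resulting criterion fails in the plane.

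\medskip

The results are stated in Section \ref{secresults} and illustrated in Section \ref{secapplic}. Section \ref{secancillary} contains the estimate on the survival probability of the chain (\ref{defY}). Upper and lower bounds on volumes are derived in Sections \ref{secupper} and \ref{seclower}, and they are combined in Section \ref{secproofs}. Section \ref{secplane} deals with circles.

\section{Statement of the results}\label{secresults}

We write $\leb$ for Lebesgue outer measure, $\hau^{d-1}$ for surface measure (as an outer measure), $S(a,r)$ for the sphere with center $a$ and radius $r>0$, and $B(0,R)$ for the open ball of radius $R$. The letter $C$ denotes positive constants that depend only on $d$.

The energy of a Borel probability measure $\mu$ on $\R^d$ is
\[
I(\mu)=\iint\frac{\mu(\dd a)\,\mu(\dd a')}{|a-a'|}.
\]
The capacity $\capa U$ of an open set $U$ is the supremum of $1/I(\mu)$ over the probability measures with compact support in $U$. For an arbitrary set $E$, we let $\capa E$ be the infimum of $\capa U$ over the open sets $U\supseteq E$. This set function is monotone, translation invariant, homogeneous of degree one under dilations and countably subadditive. Moreover, a Borel set has positive capacity if and only if it carries a probability measure of finite energy. These facts may be found in \cite[Chapter II]{Landkof}.

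\medskip

Our main result, proved in Section \ref{secproofs}, is the following characterization. It requires no measurability assumption.

\begin{thm}\label{thmspheres}
Let $d\geq 3$ and $E\subseteq\R^d$. The following assertions are equivalent:
\begin{enumerate}
\item\label{sa} $\capa E=0$;
\item\label{sb} $E$ is packable;
\item\label{sc} there is a null set $K$ such that every point of $E$ is the center of a sphere $S$ with $\hau^{d-1}(K\cap S)>0$.
\end{enumerate}
More precisely, for every $d\geq 2$, if $\capa E=0$ then the union of the spheres $S(a,r(a))$, for $a\in E$, is almost surely a null set. If $E$ is also compact, the same is true of the closure of this union.
\end{thm}

When $E$ is not packable, one may ask how small the union can be. For $\delta>0$, let $A^\delta$ denote the open $\delta$-neighborhood of a set $A$, and let $A^0=A$. For $\delta\geq 0$, put
\[
v_\delta(E)=\inf_K\leb(K^\delta),
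\]
where $K$ ranges over the sets containing, for each $a\in E$, a sphere with center $a$ and radius in $[1,2]$. Let $\delta_0=w_{j_0}/12$.

\begin{thm}\label{thmvolume}
Let $d\geq 3$. For every $E\subseteq[0,1]^d$ and every $\delta\in[0,\delta_0]$,
\[
C^{-1}\capa(E^\delta)\leq v_\delta(E)\leq C\capa(E^\delta).
\]
The upper bound also holds for $d=2$.
\end{thm}

The same capacity governs hyperplanes. For $a\in\sph$ and $t\in\R$, let $H(a,t)=\{z\in\R^d \:|\: z\cdot a=t\}$.

\begin{thm}\label{thmplanes}
Let $d\geq 2$ and let $\Omega\subseteq\sph$ be compact. The following assertions are equivalent:
\begin{enumerate}
\item\label{pa} $\capa\Omega=0$;
\item\label{pb} some closed null set contains a hyperplane orthogonal to each $a\in\Omega$;
\item\label{pc} there is a null set $K$ such that, for each $a\in\Omega$, one has $\hau^{d-1}(K\cap H(a,t))>0$ for some $t\in\R$.
\end{enumerate}
\end{thm}

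Lastly, the assumption $d\geq 3$ cannot be removed from Theorem \ref{thmspheres}. This is shown in Section \ref{secplane}.

\begin{thm}\label{thmcircles}
There are a compact set $E\subseteq\R^2$ with $\capa E>0$ and a compact null set that contains, for each $a\in E$, a circle with center $a$ and radius in $[1,2]$.
\end{thm}

\begin{rem}
In the plane, zero capacity is therefore sufficient but not necessary for a set to be packable. We do not obtain a characterization in that case.
\end{rem}

\section{Applications}\label{secapplic}

\subsection{Polar sets and fractal percolation}

For $d=3$, our capacity is the Newtonian one. By Kakutani's theorem, a compact subset of $\R^3$ has zero capacity if and only if Brownian motion started outside it almost surely never hits it, see \cite[Chapter 8]{MortersPeres}. So a compact subset of $\R^3$ is packable exactly when it is polar. By Theorem \ref{thmvolume}, if $E\subseteq[0,1]^3$ is compact, then $v_0(E)$ is comparable to the probability that a Brownian path started at $(2,2,2)$ visits $E$.

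A similar description holds for all $d\geq 3$. Consider the fractal percolation process in $[0,1]^d$ that keeps each dyadic subcube with probability $1/2$. The probability that its limit set meets a compact set $E\subseteq[0,1]^d$ is comparable to $\capa E$, see \cite{Lyons,Peres}. It is thus also comparable to $v_0(E)$.

\subsection{Sets of dimension one}

A Borel set of $\sigma$-finite length has zero capacity, see \cite[Theorem 8.7]{Mattila}. Theorem \ref{thmspheres} shows that every such set is packable, in any dimension $d\geq 2$ and whether or not it is rectifiable. The true borderline lies further, as the following generation-dependent construction shows.

Let $\ell_0=1$ and $0<\ell_{k+1}\leq\ell_k/3$. Starting from $[0,1]^d$, replace each cube of side $\ell_k$ by the $2^d$ cubes of side $\ell_{k+1}$ located at its corners, and let $E$ be the limit set.

\begin{prp}
For $d\geq 3$, this set $E$ is packable if and only if
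\[
\sum_{k=0}^\infty\frac{1}{2^{dk}\ell_k}=\infty.
\]
\end{prp}

\begin{proof}
If two points of $E$ lie in the same cube of step $k$ but in different cubes of step $k+1$, their distance is between $\ell_k/3$ and $\sqrt{d}\,\ell_k$. Moreover, $\sum_{i\leq k}1/\ell_i\leq 3/(2\ell_k)$. So the energy of a probability measure $\mu$ on $E$ is comparable to $\sum_k\ell_k^{-1}\sum_Q\mu(Q)^2$, where $Q$ ranges over the cubes of step $k$. The inner sum is at least $2^{-dk}$, with equality for the uniform measure. We conclude by Theorem \ref{thmspheres}.
\end{proof}

For example, let $\ell_k=2^{-dk}(k+1)^\gamma$ with $0<\gamma\leq 4/3$. All these sets have dimension one and non-$\sigma$-finite length, and they are packable precisely when $\gamma\leq 1$.

\subsection{Besicovitch sets}

The unit circle has zero capacity, whereas $\sph$ has positive capacity for $d\geq 3$. Theorem \ref{thmplanes} therefore contains both the theorem of A.~Besicovitch and that of J.~Marstrand and K.~Falconer, and it decides every compact set of directions in between. In particular, any compact set of normals with $\sigma$-finite length can be accommodated in a closed null set.

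\section{Ancillary results}\label{secancillary}

Throughout this section, we fix integers $N\geq j\geq 0$, a cube $Q_0\in\cubes_j$, a family $\fam\subseteq\cubes_N$ of subcubes of $Q_0$ and a $1$-Lipschitz function $\ph:\R^d\to\R$. The variables $W_Q$ and $Y_Q$ are given by (\ref{defW}) and (\ref{defY}). Our goal is the next estimate, whose constant does not depend on $N$, $\fam$ or $\ph$.

\begin{prp}\label{prpsurvival}
If an open set $U$ contains the closures of the cubes of $\fam$, then
\[
\prob\bigl(|Y_Q|\leq 1/2\text{ for some }Q\in\fam\bigr)\leq 9\cdot 12^d\cdot 4^j\capa U.
\]
\end{prp}

\subsection{A recursion for the survival probabilities}

Let $P$ be a son of a cube $Q\in\cubes_k$, with $k\geq j$. Then
\begin{equation}\label{transition}
Y_P=4Y_Q+D_P+\xi_P\qquad\text{with}\qquad D_P=\frac{\ph(c_Q)-\ph(c_P)}{w_{k+1}}.
\end{equation}
The number $D_P$ is deterministic. As $|c_Q-c_P|\leq\frac32\sqrt{d}\,4^{-k-1}=w_{k+1}/4$, we have
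\begin{equation}\label{drift}
|D_P|\leq 1/4.
\end{equation}

For a cube $Q\subseteq Q_0$ of generation at most $N$ and for $y\in\R$, let $q_Q(y)$ be the probability that the chain (\ref{transition}), started from the state $y$ at $Q$, belongs to $[-1/2,1/2]$ at some cube of $\fam$ contained in $Q$. If $\gene{Q}=N$, then $q_Q$ is the indicator function of $[-1/2,1/2]$ when $Q\in\fam$, and is zero otherwise. If $\gene{Q}<N$, the independence of the subtrees gives
\begin{equation}\label{recq}
q_Q(y)=1-\prod_P\bigl(1-u_P(y)\bigr),\qquad u_P(y)=\frac12\int_{-1}^1 q_P(4y+D_P+s)\,\dd s,
\end{equation}
where $P$ ranges over the sons of $Q$. We consider the numbers
\[
m_Q=4^{-\gene{Q}}\int_\R q_Q(y)\,\dd y.
\]
In generation $N$, we thus have $m_Q=4^{-N}$ if $Q\in\fam$, and $m_Q=0$ otherwise.

\begin{lem}\label{lemrec}
For every cube $Q\subseteq Q_0$ of generation $k<N$,
\[
m_Q\leq\sum_P m_P-\frac{4^k}{2M}\sum_{P\neq P'}m_Pm_{P'},
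\]
where the sums range over the sons of $Q$ and over the ordered pairs of distinct sons.
\end{lem}

\begin{proof}
All the functions $q_Q$ vanish outside $[-1/2,1/2]$. Indeed, this holds in generation $N$, and it passes from the sons to the father by (\ref{recq}), since $|y|>1/2$ and $|s|\leq 1$ imply $|4y+D_P+s|>3/4$.

Fubini's theorem gives
\begin{equation}\label{meanu}
\int_\R u_P(y)\,\dd y=\frac14\int_\R q_P(y)\,\dd y=4^km_P.
\end{equation}
If $|y|\leq 1/16$, then $|4y+D_P|\leq 1/2$ by (\ref{drift}), so the interval $4y+D_P+[-1,1]$ contains $[-1/2,1/2]$. Hence, for all the sons at once,
\begin{equation}\label{flatu}
|y|\leq\frac1{16}\qquad\Longrightarrow\qquad u_P(y)=\frac12\int_\R q_P(s)\,\dd s=2\cdot 4^km_P.
\end{equation}

Any integer $Z\in\{0,\ldots,M\}$ satisfies $\ind_{\{Z\geq 1\}}\leq Z-Z(Z-1)/M$. Let us apply this to a sum of independent Bernoulli variables with parameters $u_P(y)$ and take expectations. By (\ref{recq}), we get
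\[
q_Q(y)\leq\sum_P u_P(y)-\frac1M\sum_{P\neq P'}u_P(y)u_{P'}(y).
\]
We integrate over $y$, using (\ref{meanu}) for the first sum and keeping only the range $|y|\leq 1/16$ in the second one. By (\ref{flatu}),
\[
4^km_Q\leq 4^k\sum_P m_P-\frac{1}{8M}\cdot 4\cdot 4^{2k}\sum_{P\neq P'}m_Pm_{P'},
\]
which is the desired inequality.
\end{proof}

\subsection{Flows and energy}

For $a,a'\in Q_0$, let $g(a,a')\in[j,\infty]$ be the supremum of the generations of the cubes containing both points. The tree energy of a probability measure $\mu$ on $Q_0$ is
\[
J(\mu)=\iint 4^{g(a,a')}\,\mu(\dd a)\,\mu(\dd a').
\]
We now send a unit flow down the tree, dividing it at each cube in proportion to the numbers $m_P$. The negative term in Lemma \ref{lemrec} pays for the energy created by this division.

\begin{lem}\label{lemflow}
Let $Q\subseteq Q_0$ be a cube of generation at most $N$ with $m_Q>0$. Then the union of the cubes of $\fam$ contained in $Q$ carries a probability measure $\mu_Q$ such that
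\[
J(\mu_Q)\leq\frac{2M}{m_Q}.
\]
\end{lem}

\begin{proof}
We argue by downward induction on $k=\gene{Q}$. If $k=N$, then $Q\in\fam$ and $m_Q=4^{-N}$. Let $\mu_Q$ be the normalized Lebesgue measure on $Q$. Since $d\geq 2$,
\[
J(\mu_Q)\leq\sum_{i\geq N}4^i\,4^{-d(i-N)}\leq\frac43\,4^N\leq\frac{2M}{m_Q}.
\]

Let $k<N$ and $\sigma=\sum_P m_P$. Lemma \ref{lemrec} shows that $\sigma\geq m_Q>0$. Define $\mu_Q=\sigma^{-1}\sum_P m_P\,\mu_P$, omitting the sons for which $m_P=0$. Two points lying in different sons of $Q$ satisfy $g(a,a')=k$. Thus, by the induction hypothesis and Lemma \ref{lemrec},
\begin{align*}
J(\mu_Q)&=\frac1{\sigma^2}\sum_P m_P^2J(\mu_P)+\frac{4^k}{\sigma^2}\sum_{P\neq P'}m_Pm_{P'}\\
&\leq\frac{2M}{\sigma}+2M\,\frac{\sigma-m_Q}{\sigma^2}
\leq\frac{2M}{\sigma}+2M\,\frac{\sigma-m_Q}{\sigma\,m_Q}=\frac{2M}{m_Q}.\qedhere
\end{align*}
\end{proof}

The next lemma is a special case of a result of \cite{PemantlePeres}. We include its short proof.

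\begin{lem}\label{lemenergy}
Every probability measure $\mu$ on $Q_0$ satisfies $I(\mu)\leq 3^{d+2}J(\mu)$.
\end{lem}

\begin{proof}
For all $a$ and $a'$,
\[
\frac1{|a-a'|}\leq 4^j+\sum_{k\geq j}4^{k+1}\ind_{\{|a-a'|\leq 4^{-k}\}}.
\]
Two points at distance at most $4^{-k}$ lie in equal or adjacent cubes of $\cubes_k$. As $2\mu(Q)\mu(Q')\leq\mu(Q)^2+\mu(Q')^2$, the set of such pairs has $\mu\otimes\mu$-measure at most $3^d\sum_{Q\in\cubes_k}\mu(Q)^2$. Furthermore,
\[
\sum_{k\geq j}4^k\sum_{Q\in\cubes_k}\mu(Q)^2=\iint\sum_{k=j}^{g(a,a')}4^k\,\mu(\dd a)\,\mu(\dd a')\leq\frac43J(\mu).
\]
Since $4^j\leq J(\mu)$, we obtain $I(\mu)\leq(1+16\cdot 3^{d-1})J(\mu)\leq 3^{d+2}J(\mu)$.
\end{proof}

\subsection{Proof of Proposition \ref{prpsurvival}}

The variable $Y_{Q_0}$ is a translate of $\xi_{Q_0}$. Its density is at most $1/2$, and it is independent of the variables $\xi_P$ for $P\subsetneq Q_0$. The probability to be estimated is therefore
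\[
\esp[q_{Q_0}(Y_{Q_0})]\leq\frac12\int_\R q_{Q_0}(y)\,\dd y=\frac{4^j}{2}\,m_{Q_0}.
\]
We may assume that $m_{Q_0}>0$. The measure $\mu_{Q_0}$ of Lemma \ref{lemflow} has compact support in $U$, so that Lemma \ref{lemenergy} yields
\[
m_{Q_0}\leq\frac{2M}{J(\mu_{Q_0})}\leq\frac{2M\,3^{d+2}}{I(\mu_{Q_0})}\leq 18\cdot 12^d\capa U.
\]
This completes the proof.

\section{Upper bound on the volume}\label{secupper}

In this section, $d\geq 2$. We begin with spheres, so that $j=j_0$ and the radii are given by (\ref{defr}). With a finite family $\fam\subseteq\cubes_N$, where $N\geq j_0$, we associate the random compact set
\[
K(\fam)=\bigcup_{Q\in\fam}\Bigl\{z\in\R^d \:\Big|\: \bigl||z-c_Q|-\tfrac32-W_Q\bigr|\leq\tfrac12w_N\Bigr\}.
\]

\begin{prp}\label{prpshells}
Let $\fam\subseteq\cubes_N$ be a family of cubes contained in $[-1,2]^d$, whose closures lie in an open set $U$.
\begin{enumerate}
\item\label{sh1} If $a$ belongs to a cube of $\fam$, then $K(\fam)$ contains every point at distance at most $w_N/12$ from $S(a,r(a))$.
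\item\label{sh2} We have $\esp[\leb(K(\fam))]\leq C\capa U$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $a\in Q\in\fam$ and $||z-a|-r(a)|\leq w_N/12$. By (\ref{basic}),
\[
\bigl||z-c_Q|-\tfrac32-W_Q\bigr|\leq\frac{w_N}{12}+|a-c_Q|+|b(a)-W_Q|\leq\frac{w_N}{2},
\]
which proves (\ref{sh1}). Next, fix $z$ and let $\ph(a)=|z-a|-3/2$. Then $z\in K(\fam)$ if and only if $|Y_Q|\leq 1/2$ for some $Q\in\fam$. At most $C$ cubes of $\cubes_{j_0}$ meet $[-1,2]^d$. Applying Proposition \ref{prpsurvival} in each of them, we get $\prob(z\in K(\fam))\leq C\capa U$. As $K(\fam)\subseteq[-4,5]^d$, Fubini's theorem gives (\ref{sh2}).
\end{proof}

We now let $N$ tend to infinity.

\begin{prp}\label{prpupper}
Let $E\subseteq[0,1]^d$ and let $U\supseteq E$ be open. There is a random Borel set $K_U$ that contains $\bigcup_{a\in E}S(a,r(a))$ and satisfies $\esp[\leb(K_U)]\leq C\capa U$. If $E$ is compact, then $K_U$ contains the closure of this union.
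\end{prp}

\begin{proof}
We may assume that $U\subseteq(-1,2)^d$. Let $\fam_N$ consist of the cubes of $\cubes_N$ whose closures lie in $U$, and put $K_U=\liminf_N K(\fam_N)$. The bound on $\esp[\leb(K_U)]$ follows from Proposition \ref{prpshells}(\ref{sh2}) and Fatou's lemma. Each $a\in E$ belongs to a cube of $\fam_N$ for all large $N$, so $S(a,r(a))\subseteq K_U$ by Proposition \ref{prpshells}(\ref{sh1}). If $E$ is compact, then it is covered by $\fam_N$ for all large $N$. For these $N$, the closed set $K(\fam_N)$ contains the whole union, hence its closure.
\end{proof}

\medskip

For hyperplanes, the Lipschitz constant of $a\mapsto z\cdot a$ is unbounded as $z$ varies. We shall therefore proceed by successive approximations, based on the following result. A function on $\Omega\subseteq\sph$ is called a {\em step function} if, for some $j$, it is constant on $\Omega\cap Q$ for every $Q\in\cubes_j$.

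\begin{prp}\label{prpstep}
Let $\Omega\subseteq\sph$ be compact with $\capa\Omega=0$, let $t$ be a step function on $\Omega$ and let $R,\eps>0$. There exist a step function $t'$ with $|t'-t|\leq\eps$, a real $\delta>0$ and a compact set $G$ with $\leb(G)\leq\eps$ such that, for all $a\in\Omega$ and $z\in B(0,R)$,
\[
|z\cdot a-t'(a)|\leq\delta\qquad\Longrightarrow\qquad z\in G.
\]
\end{prp}

\begin{proof}
Fix $j$ so large that $t$ is constant on the trace of each cube of $\cubes_j$ and that $4Rw_j/3\leq\eps$. We use this $j$ in (\ref{defW}). Let $U\supseteq\Omega$ be open, and take $N\geq j$ so large that the family $\fam$ of the cubes of $\cubes_N$ meeting $\Omega$ has all its closures in $U$. For $Q\in\fam$, let $t_Q$ be the value of $t$ on $\Omega\cap Q$, and define $t'=t_Q+RW_Q$ on that set. Then $|t'-t|\leq\eps$ by (\ref{basic}). Put $\delta=Rw_N/4$ and
\[
G=\bigcup_{Q\in\fam}\Bigl\{z\in\R^d \:\Big|\: |z|\leq R\text{ and }|z\cdot c_Q-t_Q-RW_Q|\leq\tfrac12Rw_N\Bigr\}.
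\]
The implication in the statement holds because $|z\cdot(a-c_Q)|\leq Rw_N/12$ when $a\in Q$ and $|z|\leq R$.

Fix $z$ with $|z|\leq R$ and a cube $Q_0\in\cubes_j$ meeting $\Omega$. Let $t_0$ be the value of $t$ on $\Omega\cap Q_0$. The function $\ph(a)=(z\cdot a-t_0)/R$ is $1$-Lipschitz, and for the cubes $Q\subseteq Q_0$ the second condition in the definition of $G$ reads $|Y_Q|\leq 1/2$. We apply Proposition \ref{prpsurvival}, sum over the finitely many cubes $Q_0$ and integrate over $z$. This gives $\esp[\leb(G)]\leq C'\capa U$, where $C'$ depends only on $d$, $j$ and $R$. Since $\capa\Omega=0$, we may choose $U$ so that $C'\capa U\leq\eps$. Some realization then has $\leb(G)\leq\eps$.
\end{proof}

\section{Lower bound on the volume}\label{seclower}

We rely on two classical intersection estimates. Let
\[
S_\delta(a,r)=\{z \:|\: ||z-a|-r|\leq\delta\}\qquad\text{and}\qquad H_\delta(a,t)=\{z \:|\: |z\cdot a-t|\leq\delta\}.
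\]

\begin{lem}\label{leminter}
Let $0<\delta\leq 1/2$ and $a\neq a'$.
\begin{enumerate}
\item\label{in1} If $d\geq 3$ and $r,r'\in[1,2]$, then
\[
\leb\bigl(S_\delta(a,r)\cap S_\delta(a',r')\bigr)\leq\frac{C\delta^2}{|a-a'|}.
\]
\item\label{in2} If $a,a'\in\sph$ with $|a-a'|\leq 1$, then for all $t,t'\in\R$ and $R>0$,
\[
\leb\bigl(H_\delta(a,t)\cap H_\delta(a',t')\cap B(0,R)\bigr)\leq\frac{CR^{d-2}\delta^2}{|a-a'|}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta=|a-a'|$. For (\ref{in1}), let $x$ be the coordinate along the axis through $a$ and $a'$, with origin $a$, and let $\rho$ be the distance to this axis. The distances $s=|z-a|$ and $s'=|z-a'|$ satisfy $s^2=x^2+\rho^2$ and $s'^2=(x-\theta)^2+\rho^2$. The map $(x,\rho)\mapsto(s,s')$ is injective on $\{\rho>0\}$, and $ss'\,\dd s\,\dd s'=\theta\rho\,\dd x\,\dd\rho$. After integrating over the rotations about the axis, the volume element is thus a constant multiple of
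\[
\rho^{d-2}\,\dd x\,\dd\rho=\frac{\rho^{d-3}ss'}{\theta}\,\dd s\,\dd s'.
\]
On the intersection, $s$ and $s'$ range over intervals of length $2\delta$, and $\rho,s,s'\leq 5/2$. The bound follows because $d\geq 3$.

For (\ref{in2}), the angle $\vartheta$ between $a$ and $a'$ is at most $\pi/3$, so $\sin\vartheta\geq\theta/2$. The intersection of the two slabs is the product of $\R^{d-2}$ and a parallelogram of area $4\delta^2/\sin\vartheta$, and the bound follows.
\end{proof}

\begin{prp}\label{prplower}
Let $U\subseteq\R^d$ be open and let $\lambda>0$.
\begin{enumerate}
\item\label{lo1} If $d\geq 3$, then the set
\[
V=\{a\in\R^d \:|\: \hau^{d-1}(U\cap S(a,r))>\lambda\text{ for some }r\in[1,2]\}
\]
is open and $\capa V\leq C\lambda^{-2}\leb(U)$.
\item\label{lo2} If $U\subseteq B(0,R)$, then the set
\[
V'=\{a\in\sph \:|\: \hau^{d-1}(U\cap H(a,t))>\lambda\text{ for some }t\in\R\}
\]
is open in $\sph$. Any probability measure $\mu$ whose support is a compact subset of $V'$ with diameter at most one satisfies $1/I(\mu)\leq CR^{d-2}\lambda^{-2}\leb(U)$.
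\end{enumerate}
\end{prp}

\begin{proof}
By Fatou's lemma, $(a,r)\mapsto\hau^{d-1}(U\cap S(a,r))$ is lower semicontinuous. So, for each $a\in V$, there are $r_a\in[1,2]$ and $\delta_a\in(0,1/2]$ such that $\hau^{d-1}(U\cap S(a',s))>\lambda$ whenever $|a'-a|<\delta_a$ and $|s-r_a|\leq\delta_a$. In particular, $V$ is open.

Let $\mu$ be a probability measure with compact support $F\subseteq V$ and finite energy. A finite subcover of $F$ provides a real $\delta\in(0,1/2]$ and a Borel function $\tilde r:F\to[1,2]$ such that $\hau^{d-1}(U\cap S(a,s))>\lambda$ for all $a\in F$ and $|s-\tilde r(a)|\leq\delta$. Writing $A_a=S_\delta(a,\tilde r(a))$ and integrating over $s$, we get $\leb(U\cap A_a)\geq 2\delta\lambda$. The Cauchy--Schwarz inequality and Lemma \ref{leminter}(\ref{in1}) now give
\begin{align*}
(2\delta\lambda)^2&\leq\Bigl(\int_U\int\ind_{A_a}(z)\,\mu(\dd a)\,\dd z\Bigr)^2\\
&\leq\leb(U)\iint\leb(U\cap A_a\cap A_{a'})\,\mu(\dd a)\,\mu(\dd a')\leq C\delta^2\,\leb(U)\,I(\mu).
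\end{align*}
Taking the supremum of $1/I(\mu)$ proves (\ref{lo1}).

The function $(a,t)\mapsto\hau^{d-1}(U\cap H(a,t))$ is also lower semicontinuous, since nearby hyperplanes are images of each other under rigid motions close to the identity. The same argument, with slabs $A_a=H_\delta(a,\tilde t(a))$ and Lemma \ref{leminter}(\ref{in2}), proves (\ref{lo2}).
\end{proof}

\section{Proofs of the main results}\label{secproofs}

\subsection{Proof of Theorem \ref{thmspheres}}

Let $d\geq 2$ and $\capa E=0$. Suppose first that $E\subseteq[0,1]^d$, and take open sets $U_n\supseteq E$ with $\capa U_n\to 0$. By Proposition \ref{prpupper}, the set $\bigcap_n K_{U_n}$ is almost surely null. It contains the union of the spheres $S(a,r(a))$ for $a\in E$, and also the closure of this union if $E$ is compact. The law of the function $r$ is invariant under integer translations. The general case therefore follows by cutting $E$ along closed unit cubes, finitely many of which suffice when $E$ is compact. This proves the last part of the theorem, and in particular that (\ref{sa}) implies (\ref{sb}).

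Clearly (\ref{sb}) implies (\ref{sc}). Assume now that $d\geq 3$ and that (\ref{sc}) holds with the null set $K$. For $i\in\Z$ and $n\geq 1$, let $E_{i,n}$ be the set of all $a\in E$ such that $\hau^{d-1}(K\cap S(a,s))>1/n$ for some $s\in[2^i,2^{i+1}]$. These sets cover $E$. Apply Proposition \ref{prplower}(\ref{lo1}) with $\lambda=2^{-i(d-1)}/n$ to open sets $U\supseteq 2^{-i}K$ of arbitrarily small measure. As $V\supseteq 2^{-i}E_{i,n}$, we find that $\capa E_{i,n}=0$. Countable subadditivity gives (\ref{sa}).

\subsection{Proof of Theorem \ref{thmvolume}}

Let $K$ be as in the definition of $v_\delta(E)$. Then $K^\delta$ contains a sphere with radius in $[1,2]$ centered at each point of $E^\delta$. Let $U\supseteq K^\delta$ be open and let $\lambda$ be half the area of the unit sphere. The set $V$ of Proposition \ref{prplower}(\ref{lo1}) contains $E^\delta$, so $\capa(E^\delta)\leq C\leb(U)$. Taking the infimum over $U$ and $K$ gives the lower bound.

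For $\delta=0$, the upper bound follows from Proposition \ref{prpupper} by taking the infimum over $U$. For $0<\delta\leq\delta_0$, let $N\geq j_0$ be the largest integer with $w_N\geq 12\delta$, and let $\fam$ consist of the cubes of $\cubes_N$ that meet $E$. These cubes have diameter $w_N/6<8\delta$, so their closures lie in $E^{8\delta}$. By Proposition \ref{prpshells}, the set $K(\fam)$ contains the $\delta$-neighborhood of $\bigcup_{a\in E}S(a,r(a))$, and its expected measure is at most $C\capa(E^{8\delta})$. Finally, $E^{8\delta}$ is covered by at most $C$ translates of $E^\delta$, whence $\capa(E^{8\delta})\leq C\capa(E^\delta)$.

\subsection{Proof of Theorem \ref{thmplanes}}

Assume (\ref{pa}). Let $t_0=0$ and $\eps_1=1$. For $n\geq 1$, apply Proposition \ref{prpstep} with $t=t_{n-1}$, $R=n$ and $\eps=\eps_n$. Call the resulting objects $t_n$, $\delta_n$ and $G_n$, and put $\eps_{n+1}=\min(\eps_n,\delta_n)/2$. The functions $t_n$ converge uniformly to a function $t_\infty$, and
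\[
|t_\infty-t_n|\leq\sum_{i>n}\eps_i\leq 2\eps_{n+1}\leq\delta_n.
\]
Hence $H(a,t_\infty(a))\cap B(0,n)\subseteq G_n$ for all $a\in\Omega$. Let $K$ be the closure of the union of these hyperplanes. As $G_n$ is closed and $B(0,n)$ is open, $K\cap B(0,n)\subseteq G_n$. Since $\leb(G_n)\leq\eps_n\to 0$, the set $K$ is null, and (\ref{pb}) holds.

Clearly (\ref{pb}) implies (\ref{pc}). Assume that (\ref{pc}) holds with the null set $K$, and that $\capa\Omega>0$. Then $\Omega$ carries a probability measure $\mu$ of finite energy. After restricting and normalizing $\mu$, we may suppose that its support has diameter at most one. For $n\geq 1$, let $\Omega_n$ be the set of all $a\in\Omega$ such that
\[
\hau^{d-1}\bigl(K\cap B(0,n)\cap H(a,t)\bigr)>1/n\qquad\text{for some }t\in\R.
\]
These sets cover $\Omega$. Let $U$ be open with $K\cap B(0,n)\subseteq U\subseteq B(0,n)$, and consider the set $V'\supseteq\Omega_n$ of Proposition \ref{prplower}(\ref{lo2}) for $\lambda=1/n$. If $F\subseteq V'$ is compact and $\mu(F)>0$, we apply that proposition to the normalized restriction of $\mu$ to $F$, whose energy is at most $I(\mu)/\mu(F)^2$. By inner regularity,
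\[
\mu(V')^2\leq Cn^d\,\leb(U)\,I(\mu).
\]
As $\leb(U)$ is arbitrarily small, each $\Omega_n$ is $\mu$-negligible. This contradicts $\mu(\Omega)=1$, so (\ref{pa}) holds.

\section{The case of the plane}\label{secplane}

Lemma \ref{leminter}(\ref{in1}) fails for $d=2$, because internally tangent circles stay close along a long arc. To prove Theorem \ref{thmcircles}, we arrange for such tangencies to occur at every generation, in a direction that turns slowly. Tangencies are exploited in the constructions of \cite{BesicovitchRado,KolasaWolff}, and a slowly moving point of contact appears in those of E.~Sawyer \cite{Sawyer} and C.~Bishop \cite{Bishop}. The additional ingredient is a tree that grows slightly faster than the binary one, which gives the centers positive capacity.

Let $N_0=1$ and $N_k=2^{k+\lfloor(3/2)\log_2k\rfloor}$ for $k\geq 1$. Consider the tree in which every vertex of generation $k-1$ has $N_k/N_{k-1}$ sons. It has $N_k$ vertices in generation $k$, and $N_k$ is comparable to $2^kk^{3/2}$. Write
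\[
e(\theta)=(\cos\theta,\sin\theta),\qquad\theta_k=\sum_{i=1}^k\frac1i,\qquad e_k=e(\theta_k),\qquad f_k=e(\theta_k+\pi/2).
\]
To each vertex $v$ other than the root, attach variables $\alpha_v$ and $\beta_v$, all independent and uniform on $[0,1]$. For a ray $\zeta$ with successive vertices $\zeta_1,\zeta_2,\ldots$, define
\[
a_\zeta=\sum_{i\geq 1}2^{-i}\Bigl(\alpha_{\zeta_i}e_i+\frac{\beta_{\zeta_i}}{i}f_i\Bigr)
\qquad\text{and}\qquad
r_\zeta=2-\sum_{i\geq 1}2^{-i}\alpha_{\zeta_i}\in[1,2].
\]
For $v=\zeta_k$, let $a_v$ and $r_v\in[1,2]$ be given by the same formulas with the sums stopped at $i=k$. The maps $\zeta\mapsto a_\zeta$ and $\zeta\mapsto r_\zeta$ are continuous on the compact space of rays. So the set $E$ of all points $a_\zeta$ and the union $K$ of all circles $S(a_\zeta,r_\zeta)$ are compact. Theorem \ref{thmcircles} follows from the next two lemmas.

\begin{lem}
With probability one, $\capa E>0$.
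\end{lem}

\begin{proof}
Let $\mu$ be the image under $\zeta\mapsto a_\zeta$ of the uniform probability measure on the rays. Two independent uniform rays are almost surely distinct, and they first differ in generation $k$ with probability at most $1/N_{k-1}$. For two such rays $\zeta$ and $\zeta'$, with $v=\zeta_k$, we can write
\[
a_\zeta-a_{\zeta'}=2^{-k}\Bigl((\alpha_v-x_1)e_k+\frac{\beta_v-x_2}{k}f_k\Bigr),
\]
where $(x_1,x_2)$ is independent of $(\alpha_v,\beta_v)$. The norm of a vector is at least the modulus of each of its two coordinates. Therefore
\[
\frac1{|a_\zeta-a_{\zeta'}|}\leq 2^kk^{1/4}\,|\alpha_v-x_1|^{-3/4}\,|\beta_v-x_2|^{-1/4}.
\]
The expectation of the right-hand side is at most $C2^kk^{1/4}$. It follows that
\[
\esp[I(\mu)]\leq C\sum_{k\geq 1}\frac{2^kk^{1/4}}{N_{k-1}}\leq C\sum_{k\geq 1}k^{-5/4}<\infty.\qedhere
\]
\end{proof}

\begin{lem}
For every realization, $K$ has Lebesgue measure zero.
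\end{lem}

\begin{proof}
For a vertex $v$ of generation $k\geq 1$, let
\[
G_v=\Bigl\{z\in\R^2 \:\Big|\: \bigl||z-a_v|-r_v\bigr|\leq\frac{15}{2^kk^2}\text{ and }|z-a_v-r_ve_k|\leq\frac4k\Bigr\}.
\]
This set lies in an annular sector of opening at most $C/k$, so its area is at most $C2^{-k}k^{-3}$. The sum of these areas over all vertices is at most $C\sum_kk^{-3/2}<\infty$. By the Borel--Cantelli lemma, it is enough to show that every point of $K$ belongs to infinitely many sets $G_v$.

Let $z=a_\zeta+r_\zeta e(\theta)$. Since $\theta_k\to\infty$ with steps at most one, there are infinitely many $k$ such that $\theta_k\leq\theta<\theta_{k+1}$ for a suitable determination of $\theta$ modulo $2\pi$. Fix such a $k$ and let $v=\zeta_k$. Then $z=a_v+r_ve(\theta)+\Delta$, where
\[
\Delta=\sum_{i>k}2^{-i}\Bigl(\alpha_{\zeta_i}\bigl(e_i-e(\theta)\bigr)+\frac{\beta_{\zeta_i}}{i}f_i\Bigr).
\]
For $i=k+l$ with $l\geq 1$, we have $|\theta_i-\theta|\leq l/k$. Consequently,
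\[
|e_i-e(\theta)|\leq\frac lk,\qquad|(e_i-e(\theta))\cdot e(\theta)|\leq\frac{l^2}{2k^2},\qquad|f_i\cdot e(\theta)|\leq\frac lk.
\]
As $\sum_{l\geq 1}2^{-l}l=2$ and $\sum_{l\geq 1}2^{-l}l^2=6$, we obtain
\[
|\Delta|\leq\frac{3}{2^kk}\qquad\text{and}\qquad|\Delta\cdot e(\theta)|\leq\frac{5}{2^kk^2}.
\]
Now $|z-a_v|^2-r_v^2=2r_v\,\Delta\cdot e(\theta)+|\Delta|^2$ and $r_v\geq 1$, so that
\[
\bigl||z-a_v|-r_v\bigr|\leq 2|\Delta\cdot e(\theta)|+|\Delta|^2\leq\frac{15}{2^kk^2}.
\]
In addition, $|z-a_v-r_ve_k|\leq 2|\theta-\theta_k|+|\Delta|\leq 4/k$. Thus $z\in G_v$.
\end{proof}

\end{document}
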